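\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand\bz{{\mathbb Z}}
\newcommand\bc{{\mathbb C}}
\newcommand\bp{{\mathbb P}}
\newcommand\cd{{\mathcal D}}
\DeclareMathOperator{\Mod}{Mod}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{thm0}{Theorem}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntc}[thm]{Notation}
\newtheorem{cnt}[thm]{Construction}
\numberwithin{equation}{section}

\title[Matching paths and Lagrangian spheres]
{Undecidability of matching paths and Lagrangian spheres in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove that no algorithm decides, from the monodromy
factorization of a Lefschetz pencil, whether the pencil has a matching path.
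This answers in the negative a question of Donaldson on the enumeration of
such paths. The same examples show that the existence of a Lagrangian sphere
in a closed symplectic four-manifold is undecidable. As an application, we
find a pencil without matching paths which has one in every finite quotient
of the mapping class group.
\end{abstract}

\maketitle

Let $f$ be a Lefschetz pencil on a closed oriented four-manifold $X$. An
embedded arc joining two critical values of $f$ is a \emph{matching path} if
the vanishing cycles coming from its two ends are isotopic in the complement
of the base points. In that case the two thimbles glue to a sphere, which may
be made Lagrangian for the symplectic structure determined by the pencil.

The aim of this paper is to show that the existence of matching paths, and of
Lagrangian spheres, cannot be read effectively from the monodromy.

\smallbreak
By the work of S.~Donaldson \cite{do:99} and R.~Gompf \cite{go:04}, closed
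symplectic four-manifolds with rational symplectic class are described, up to
scale, by factorizations of a boundary twist into positive Dehn twists.
Matching paths, which are due to Donaldson, extend this description to
Lagrangian spheres. D.~Auroux, V.~Mu\~noz and F.~Presas \cite{amp:05} proved
that every Lagrangian sphere comes from a matching path of a pencil of
sufficiently high degree. For rational and ruled manifolds much more is
known, since T.-J.~Li and W.~Wu \cite{lw:12} have characterized the homology
classes of Lagrangian spheres.

In the problem list \cite{au:06}, Auroux records the following question of
Donaldson: can one enumerate all the matching paths, given the monodromy
factorization? Each individual arc can be tested, so the matching paths can
certainly be listed by a search which never ends. What one wants is a finite
description of them, and the least that such a description should tell is
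whether there is any. We prove that this is impossible.

\begin{thm0}\label{undec}
There are integers $g,n,s$ such that neither of the following questions can
be decided by an algorithm whose input is the monodromy factorization of a
Lefschetz pencil of genus $g$, with $n$ base points and $s$ critical points.
\begin{enumerate}[\rm(i)]
\item Does the pencil have a matching path?
\item Does the closed symplectic four-manifold determined by the pencil
contain a Lagrangian sphere?
\end{enumerate}
\end{thm0}

The closest earlier result that we know is due to E.~Liberman and M.~Teicher
\cite{lt:05}, who proved that Hurwitz equivalence of arbitrary tuples of
braids is undecidable. Like them, and like T.~Makanina \cite{ma:81} before, we
use the subgroups of a product of two free groups introduced by K.~Mihailova
\cite{mi:58}. On the other hand, every finitely presented group is the
fundamental group of a closed symplectic four-manifold \cite{go:95}. These
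facts do not give Theorem \ref{undec}. One needs a construction in which a
relation in a group produces an \emph{embedded} arc, and in which the failure
of the relation excludes \emph{all} spheres of square $-2$. This is the
content of our main result. If $V$ is a tuple of mapping classes, we write
${}^{\varphi}V$ for the tuple obtained by replacing each entry $\tau$ by
$\varphi\tau\varphi^{-1}$.

\begin{thm0}\label{main}
Let $Q$ be a torsion-free group given by a finite presentation. There is a
Lefschetz pencil with monodromy factorization $U\cdot V$, and for each word
$w$ in the generators of $Q$ there is a mapping class $\varphi_w$, computable
from $w$, such that $U\cdot{}^{\varphi_w}V$ is the monodromy factorization of
a Lefschetz pencil $f_w$ on a closed four-manifold $X_w$ with the following
properties.
\begin{enumerate}[\rm(a)]
\item If $w=1$ in $Q$, then $f_w$ has a matching path.
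\item If $w\neq 1$ in $Q$, then the Hurewicz homomorphism
$\pi_2(X_w)\to H_2(X_w;\bz)$ is zero.
\end{enumerate}
\end{thm0}

A practical way to study a factorization is to map it to a finite group,
where its Hurwitz orbit can be computed. This technique was used by E.~Artal,
J.~Carmona and J.I.~Cogolludo \cite{acc:01} for braid monodromies. Let us say
that a tuple of elements of a group has a \emph{matching pair} if some tuple
in its Hurwitz orbit has two equal consecutive entries. A matching path gives
a matching pair in every quotient of the mapping class group. The converse
fails for finite quotients, even if all of them are used.

\begin{thm0}\label{finite}
There is a Lefschetz pencil whose factorization has a matching pair in every
finite quotient of the mapping class group, although the pencil has no
matching path and its total space contains no Lagrangian sphere.
\end{thm0}

In \S 1 we fix conventions and state the known results that will be used. In
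\S 2 we build a surface whose arcs carry labels in a free group. In \S 3 we
define the manifolds $X_w$ as Lefschetz fibrations over a surface of positive
genus, and we find a matching arc when $w=1$. In \S 4 we compute the
spherical classes when $w\neq1$. In \S 5 the fibrations are turned into
pencils on the same manifolds. The three theorems are proved in \S 6.

\section{Settings and definitions}

Commutators are written $[u,v]=u^{-1}v^{-1}uv$, and paths are composed from
left to right. Homology has integer coefficients. For a compact oriented
surface $S$, the mapping class group relative to the boundary is denoted by
$\Mod(S)$, and the positive Dehn twist along a curve $c$ by $T_c$.

\begin{dfn}\label{pencil}
A \emph{Lefschetz pencil} on a closed connected oriented four-manifold $X$ is
a smooth map $f$ to $\bp^1$, defined outside a non-empty finite set of
\emph{base points}, such that:
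\begin{enumerate}[(1)]
\item in orientation-preserving complex charts, $f$ is $[z_1:z_2]$ near each
base point and $z_1z_2$ near each critical point;
\item the fibers, which are understood to include the base points, are
connected, and each of their irreducible components contains a base point;
\item distinct critical points have distinct critical values.
\end{enumerate}
\end{dfn}

Let $S$ be a regular fiber with small disks around the base points removed.
The vanishing cycles of $f$ give a \emph{monodromy factorization}
$(\tau_1,\dots,\tau_s)$ of the boundary multitwist in $\Mod(S)$ into positive
Dehn twists. It determines the pencil, and it is well defined up to
simultaneous conjugation and the Hurwitz moves
$(\tau_i,\tau_{i+1})\mapsto(\tau_{i+1},\tau_{i+1}^{-1}\tau_i\tau_{i+1})$; see
\cite{au:06} and \cite[Chapter 8]{gs:99}.

\begin{dfn}
A \emph{matching path} of $f$ is an embedded arc in $\bp^1$ which joins two
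critical values and contains no other, and such that the two vanishing
cycles, transported along the arc to its midpoint, are isotopic in the fiber
minus the base points.
\end{dfn}

The two halves of a matching path can be taken as consecutive members of a
distinguished system of vanishing paths. Hence the factorization of a pencil
with a matching path has a matching pair.

\begin{fact}\label{symp}
A Lefschetz pencil determines, up to isotopy, a symplectic form $\omega$ on
$X$ whose class is Poincar\'e dual to the fiber \cite{go:04}. If the pencil
has a matching path, then $(X,\omega)$ contains an embedded Lagrangian sphere
\cite{amp:05,au:06}.
\end{fact}

A Lagrangian sphere has self-intersection $-2$, so its homology class is not
zero.

\smallbreak
We also need Lefschetz fibrations $p:X\to B$ with closed fiber $F$ over a
closed oriented surface $B$. Let $N\subset F$ be a union of disjoint closed
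disks and let $F^\circ$ be the closure of $F\setminus N$. All our fibrations
will contain a product subbundle $N\times B$, and their monodromy will be
taken in $\Mod(F^\circ)$. The following is standard \cite[Chapter 8]{gs:99}.

\begin{fact}\label{fibr}
A relation $T_c\prod_{i=1}^h[\alpha_i,\beta_i]=1$ in $\Mod(F^\circ)$ defines
such a fibration over a surface of genus $h$. It has one critical point, with
vanishing cycle $c$, and its monodromy group is generated by the $\alpha_i$
and the $\beta_i$.

For any Lefschetz fibration, the preimage of a closed disk with no critical
values on its boundary has the homotopy type of $F$ with a $2$-cell attached
along each vanishing cycle of a distinguished system of paths in the disk.
\end{fact}

\begin{dfn}
Let $\delta$ be a path in $B$, not necessarily embedded, which joins two
critical values of $p$ and whose interior consists of regular values. We say
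that $\delta$ is \emph{matched} if the two vanishing cycles, transported
along $\delta$ to an interior point, are isotopic in $F^\circ$.
\end{dfn}

This property depends only on the homotopy class of $\delta$ among such
paths. We end with two facts about groups.

\begin{fact}[see \cite{ko:02}]\label{perfect}
If $S$ is a compact connected oriented surface of genus at least $3$, with
any number of boundary components, then $\Mod(S)$ is perfect.
\end{fact}

\begin{fact}[see \cite{cm:99}]\label{wp}
There is a finitely presented torsion-free group with unsolvable word
problem.
\end{fact}

\section{Labelled arcs and Mihailova subgroups}

From now on we fix a torsion-free group
$Q=\langle x_1,\dots,x_k\mid\rho_1,\dots,\rho_l\rangle$.

\begin{ntc}
Let $\Phi$ be the free group on $x_0,x_1,\dots,x_k$, where $x_0$ is a new
letter, and let $R$ be the normal closure of $\rho_1,\dots,\rho_l$ in $\Phi$.
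The \emph{Mihailova subgroup} $M\subset\Phi\times\Phi$ is generated by
\begin{equation}\label{gens}
(x_i,x_i),\quad 0\leq i\leq k,\qquad\qquad(\rho_j,1),\quad 1\leq j\leq l.
\end{equation}
For a word $w$ in $x_1,\dots,x_k$ we set $\tilde w:=[w,x_0]\in\Phi$.
\end{ntc}

\begin{lema}\label{group}
If $w=1$ in $Q$, then $(\tilde w,1)\in M$. If $w\neq1$ in $Q$, then there is
a homomorphism $\Phi\to\Gamma$ which kills $R$, sends $x_0$ to an element of
infinite order, and sends $\tilde w$ to a central element $z$ of infinite
order.
\end{lema}

\begin{proof}
Conjugating $(\rho_j,1)$ by diagonal elements we see that $M$ contains
$R\times\{1\}$. If $w=1$ in $Q$, then $w\in R$, and so $\tilde w\in R$.

If $w\neq1$, then $w$ has infinite order in $Q$. Let $\langle z\rangle$ be an
infinite cyclic group. The subgroup $\langle w,z\rangle$ of
$Q\times\langle z\rangle$ is free abelian of rank two, and $w\mapsto wz$,
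$z\mapsto z$ is an automorphism of it. Take for $\Gamma$ the corresponding
HNN extension,
\[
\Gamma:=\langle\, Q\times\langle z\rangle,\ x_0\mid
x_0^{-1}wx_0=wz,\ x_0^{-1}zx_0=z\,\rangle .
\]
The base group embeds in $\Gamma$, the stable letter has infinite order, and
$[w,x_0]=z$ is central.
\end{proof}

\begin{cnt}\label{sigma}
Let $\Sigma_0$ be a surface of genus $3$ with two boundary circles. Let
$\Sigma$ be the closed surface obtained by gluing to these circles two
surfaces $\Sigma_a,\Sigma_b$ of genus $k+1$ with connected boundary. Let $W$
be a wedge of $k+1$ circles, so that $\pi_1(W)=\Phi$. We choose a map
\[
\Theta:\Sigma\to W
\]
which sends $\Sigma_0$ to the vertex, and whose restrictions to $\Sigma_a$
and to $\Sigma_b$ are surjective on fundamental groups. For instance, in a
standard basis one sends one generator of the $i$-th handle to $x_i$ and the
other to $1$.

We fix disjoint disks $D_a,D_b$ in the interior of $\Sigma_0$, and a small
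disk $D_0$ in the interior of $\Sigma_a$. We also fix disjoint connected open
sets $O_a\supset\Sigma_a\cup D_a$ and $O_b\supset\Sigma_b\cup D_b$.

For $i=0,\dots,k$, let $P^a_i$ be the diffeomorphism of $\Sigma$ obtained by
pushing $D_a$ along a loop whose image by $\Theta$ is $x_i^{-1}$. The pushing
isotopy is taken with support in $O_a\setminus D_0$, and $P_i^a$ is the
identity on $D_a$. We define $P_i^b$ in the same way, pushing $D_b$ inside
$O_b$. Since the supports are disjoint, there is a homomorphism $\Lambda$
from $\Phi\times\Phi$ to the group of diffeomorphisms of $\Sigma$ with
\[
\Lambda(x_i,1)=P^a_i,\qquad \Lambda(1,x_i)=P_i^b .
\]
\end{cnt}

\begin{dfn}
A \emph{connecting arc} is an embedded arc $e\subset\Sigma\setminus D_0$
which goes from $\partial D_a$ to $\partial D_b$ and is otherwise disjoint
from these two disks. Its \emph{label} $\ell(e)\in\Phi$ is the class of the
loop $\Theta\circ e$.
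\end{dfn}

We fix a connecting arc $e_0$ in the interior of $\Sigma_0$. Note that
$\ell(e_0)=1$. Let $\Sigma_0^\circ$ be the closure of
$\Sigma_0\setminus(D_a\cup D_b)$.

\begin{lema}\label{labels}
For every connecting arc $e$ one has
$\ell(\Lambda(u,v)(e))=u\,\ell(e)\,v^{-1}$. Diffeomorphisms supported in
$\Sigma_0^\circ$ preserve labels.
\end{lema}

\begin{proof}
During the isotopy which defines $P_i^a$, the initial point of $e$ traces a
loop $\lambda$ with image $x_i^{-1}$, and the final point does not move.
Hence $e$ is homotopic in $\Sigma$ to $\lambda\cdot P_i^a(e)$, and
$\ell(P_i^a(e))=x_i\ell(e)$. In the same way
$\ell(P_i^b(e))=\ell(e)x_i^{-1}$. This gives the formula. A diffeomorphism
$h$ supported in $\Sigma_0^\circ$ satisfies $\Theta\circ h=\Theta$.
\end{proof}

\begin{cnt}\label{fiber}
Let $F$ be the closed surface obtained from $\Sigma$ by replacing $D_a$ and
$D_b$ by one-holed tori $S_a$ and $S_b$. Their oriented boundaries are
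denoted by $a$ and $b$. Let $\Theta_F:F\to W$ be a map which agrees with
$\Theta$ outside $S_a\cup S_b$, and which sends both $\pi_1(S_a)$ and
$\pi_1(S_b)$ onto $\langle x_0\rangle$.

We choose a complex structure on $F$ and a meromorphic function $\psi$ of
degree at least two, with simple poles and non-degenerate critical points.
After scaling $\psi$, all its critical values have modulus less than $1$.
Then
\[
N:=\{|\psi|\geq1\}
\]
is a union of disjoint disks, one around each pole, and $1/\psi$ is a
coordinate on each of them. Moving the complex structure and $\psi$ by an
isotopy, we arrange that $N$ lies in the interior of $S_a\cup D_0$ and meets
both $S_a$ and $D_0$. The function $\psi$ will not be used until \S 5.
\end{cnt}

A diffeomorphism of $\Sigma$ which is the identity on $D_a\cup D_b\cup D_0$
defines a diffeomorphism of $F$, equal to the identity on $S_a\cup S_b$, and
hence an element of $\Mod(F^\circ)$. We use the same name for all three.

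\begin{ntc}
For a connecting arc $e$, let $C(e)\subset F$ be a regular neighborhood of
$S_a\cup e\cup S_b$, and let $c(e):=\partial C(e)$ with the boundary
orientation. Thus $C(e)$ is the union of $S_a$, $S_b$ and a pair of pants, in
which $c(e)$ is homologous to $a+b$. We set
\[
c:=c(e_0),\qquad \varphi_w:=\Lambda(\tilde w,1).
\]
\end{ntc}

\section{Lefschetz fibrations over a surface of positive genus}

The curve $c$ lies in $\Sigma_0^\circ$, which has genus $3$. By Fact
\ref{perfect} we may fix a relation
\begin{equation}\label{rel}
T_c\prod_{i=1}^h[\alpha_i,\beta_i]=1,\qquad
\alpha_i,\beta_i\in\Mod(\Sigma_0^\circ).
\end{equation}

\begin{cnt}\label{xw}
Let $Z_2$ be the fibration with fiber $F$ defined by \eqref{rel}. Let $Z_1$
be the one defined by the same relation followed by a trivial commutator
$[\Lambda(m),1]$ for each generator $m$ in \eqref{gens}. The monodromy group
of $Z_1$ contains $\Lambda(M)$. The critical value of $Z_i$ is denoted by
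$q_i$.

Let $X'_w\to B'$ be the fiber sum of $Z_1$ and $Z_2$ in which the fiber of
$Z_2$ is identified with that of $Z_1$ by means of $\varphi_w$. Let
$\gamma\subset B'$ be the circle along which the bases are glued.

Next we add a handle with trivial monodromy. Choose a disk $\Delta\subset B'$
of regular values on the side of $Z_1$, a trivialization over $\Delta$ which
extends that of $N\times B'$, and two disjoint disks $\Delta_1,\Delta_2$ in
the interior of $\Delta$. Remove the part of $X'_w$ lying over the interiors
of $\Delta_1$ and $\Delta_2$, and glue $F\times\partial\Delta_1$ to
$F\times\partial\Delta_2$ by the identity of $F$ times an
orientation-reversing diffeomorphism of circles. The result is a Lefschetz
fibration
\[
p:X_w\to B .
\]
\end{cnt}

The circle $\gamma$ divides $B$ into two surfaces $B_1\ni q_1$ and
$B_2\ni q_2$. The pieces $p^{-1}(B_1)$ and $p^{-1}(B_2)$ do not depend on
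$w$; only their gluing $\varphi_w\times\mathrm{id}_\gamma$ does.

We take as reference fiber a fiber of the first piece over a point of
$\gamma$. For suitable paths, the vanishing cycles of $q_1$ and $q_2$ are $c$
and $\varphi_w(c)$. The monodromy group $G_w$ is generated by $\Lambda(M)$,
by the $\alpha_i,\beta_i$, and by the $\varphi_w\alpha_i\varphi_w^{-1}$,
$\varphi_w\beta_i\varphi_w^{-1}$. Each singular fiber $p^{-1}(q_i)$ has two
components, and we denote by $C_i$ the one which contains $S_a$ and $S_b$.

\begin{prop}\label{arc}
If $w=1$ in $Q$, there is an embedded matched arc in $B$ from $q_1$ to
$q_2$.
\end{prop}

\begin{proof}
By Lemma \ref{group}, $\varphi_w$ belongs to $\Lambda(M)$, and hence to the
monodromy group of $Z_1$. Parallel transport along some loop therefore
carries $c$ to $\varphi_w(c)$. This gives a matched path $\delta'$ from $q_1$
to $q_2$ in $B'$, which may have self-intersections. We use the handle to
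remove them.

Choose disjoint embedded arcs in $B'$, say $\delta_1$ from $q_1$ to
$\partial\Delta_1$ and $\delta_2$ from $\partial\Delta_2$ to $q_2$. We ask
that they meet $\Delta_1\cup\Delta_2$ only at these ends, and that these ends
be identified in $B$. Let $\eta$ be a path in $\Delta$ from the first end to
the second one. Then $\delta'$ is homotopic to
$\delta_1\cdot\eta\cdot\lambda\cdot\delta_2$ for some loop $\lambda$ in
$B'\setminus(\{q_1,q_2\}\cup\Delta_1)$.

Push $\Delta_2$ along $\lambda^{-1}$, by an isotopy of $B'$ which fixes
$\Delta_1$ and a neighborhood of $\{q_1,q_2\}$. We get a diffeomorphism $H$
which is the identity on $\Delta_1\cup\Delta_2$. The arcs $H(\delta_1)$ and
$H(\delta_2)$ are embedded and disjoint, and they avoid the interiors of
$\Delta_1$ and $\Delta_2$. Their union is thus an embedded arc $\delta$ in
$B$. By the construction of the handle, parallel transport along $\delta$
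agrees with parallel transport along $H(\delta_1)\cdot\eta\cdot H(\delta_2)$
in $B'$. Finally, the isotopy shows that $H(\delta_1)$ is homotopic to
$\delta_1$ and $H(\delta_2)$ to $\lambda\cdot\delta_2$, without crossing
critical values. Hence $\delta$ is matched.
\end{proof}

\section{Spherical classes}

Throughout this section we assume that $w\neq1$ in $Q$. Let $\Phi\to\Gamma$
and $z$ be as in Lemma \ref{group}, and let $\bar\ell(e)$ be the image of
$\ell(e)$ in $\Gamma$.

\begin{lema}\label{types}
Along any path, the vanishing cycle of $q_1$ is a curve $c(e)$ with
$\bar\ell(e)=1$, and the vanishing cycle of $q_2$ is a curve $c(e)$ with
$\bar\ell(e)=z$.
\end{lema}

\begin{proof}
By Lemma \ref{labels}, $\Lambda(x_i,x_i)$ acts on the values of $\bar\ell$ by
conjugation. All the other generators of $G_w$ act trivially on them: this
holds for $\Lambda(\rho_j,1)$ because $R$ dies in $\Gamma$, it holds for
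$\alpha_i$ and $\beta_i$ by the same lemma, and then it holds for their
conjugates by $\varphi_w$. So $G_w$ fixes central values. The vanishing
cycles are the images under $G_w$ of $c(e_0)$ and of $c(\varphi_w(e_0))$, and
we have $\bar\ell(e_0)=1$ and $\bar\ell(\varphi_w(e_0))=z$.
\end{proof}

Let $\hat F\to F$ be the pull-back by $\Theta_F$ of the $\Gamma$-covering of
$W$. Since $\Theta_F$ sends $a$ and $b$ to the vertex, their preimages
consist of circles $a_\xi$ and $b_\xi$, indexed by $\xi\in\Gamma$. The lift
of a connecting arc $e$ which starts on $a_\xi$ ends on
$b_{\xi\bar\ell(e)}$.

\begin{lema}\label{indep}
The classes of the circles $a_\xi,b_\xi$ are linearly independent in
$H_1(\hat F)$. The preimage of $c(e)$ consists of circles, whose classes are
$a_\xi+b_{\xi\bar\ell(e)}$, $\xi\in\Gamma$.
\end{lema}

\begin{proof}
The fundamental group of each of the three components of
$F\setminus(a\cup b)$ has infinite image in $\Gamma$, since this image
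contains a conjugate of $x_0$. Hence no component of the complement of the
circles $a_\xi,b_\xi$ in $\hat F$ is relatively compact. A finite $2$-chain
whose boundary is supported on these circles has constant multiplicity on
each such component, so it is zero. This proves the first assertion.

The fundamental group of the pair of pants bounded by $a$, $b$ and $c(e)$ is
generated by conjugates of $a$ and $b$, so it dies in $\Gamma$. Each lift of
this pair of pants is therefore bounded by a lift of $c(e)$ and by the two
circles which contain the ends of a lift of $e$.
\end{proof}

\begin{prop}\label{hurewicz}
If $w\neq1$ in $Q$, then every map $S^2\to X_w$ is null-homologous.
\end{prop}

\begin{proof}
The universal cover of $B$ is a plane. The sphere lifts to the pull-back of
$X_w$ to this plane, and by compactness it lies in the part $Y$ over a closed
disk, whose boundary may be assumed to contain no critical value. By Fact
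\ref{fibr} and Lemma \ref{types}, $Y$ is homotopy equivalent to $F$ with
finitely many $2$-cells $\sigma$ attached along curves $c(e_\sigma)$. We say
that $\sigma$ has type $i$ if its critical value lies over $q_i$. Thus
$\bar\ell(e_\sigma)$ is $1$ for type $1$, and $z$ for type $2$.

Orient $\sigma$ so that $C_\sigma:=C(e_\sigma)+\sigma$ is a cycle. The group
$H_2(Y)$ is freely generated by $[F]$ and the $[C_\sigma]$, so the class of
the sphere is
\[
m[F]+\sum_\sigma n_\sigma[C_\sigma].
\]
The map $Y\to X_w$ sends $[C_\sigma]$ to $[C_i]$, where $i$ is the type of
$\sigma$. It is enough to prove that $m=0$ and that, for each type, the sum
of the $n_\sigma$ is zero.

\smallbreak
Collapsing the handles of $S_a$ and $S_b$ gives a map $F\to\Sigma$ of degree
one, which sends each $C(e_\sigma)$ into a disk. It extends to $Y$ in such a
way that $C_\sigma$ is sent into the same disk. The sphere is then mapped to
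the class $m[\Sigma]$. Since $\pi_2(\Sigma)=0$, we get $m=0$.

\smallbreak
By Lemma \ref{indep}, the covering $\hat F\to F$ extends to a covering
$\hat Y\to Y$. The sphere lifts to $\hat Y$, where it defines a finite
cellular $2$-cycle. The boundary of a lifted cell of type $1$ has class
$-(a_\xi+b_\xi)$ for some $\xi$, and that of a lifted cell of type $2$ has
class $-(a_\xi+b_{\xi z})$. Let $\mu_\xi$, respectively $\nu_\xi$, be the sum
of the coefficients in our cycle of all the lifted cells of type $1$,
respectively of type $2$, with index $\xi$. The rest of the cycle is a chain
in $\hat F$, and hence
\[
\sum_\xi\mu_\xi(a_\xi+b_\xi)+\sum_\xi\nu_\xi(a_\xi+b_{\xi z})=0
\quad\text{in }H_1(\hat F).
\]
By Lemma \ref{indep}, $\mu_\xi+\nu_\xi=0$ and $\mu_\xi+\nu_{\xi z^{-1}}=0$
for all $\xi$. Therefore $\nu_\xi=\nu_{\xi z^{-1}}$. Since $\nu$ has finite
support and $z$ has infinite order, $\nu=0$, and then $\mu=0$. The sums of
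the $n_\sigma$ over the two types are $\sum_\xi\mu_\xi$ and
$\sum_\xi\nu_\xi$, so both vanish.
\end{proof}

\section{From fibrations to pencils}

On a product of two Riemann surfaces, the product of two generic meromorphic
functions, one on each factor, defines a pencil. We show that this formula
can be transplanted to $X_w$. Building a pencil around reducible members is a
familiar device; compare the stabilization procedure in \cite{sm:01}.

\begin{cnt}\label{cover}
Let $E\subset\bp^1$ be the unit circle. Cap off $B_1$ and $B_2$ with disks,
and choose simple branched coverings $r_1,r_2$ of $\bp^1$ by the resulting
closed surfaces. We take the branch values of $r_1$ inside $E$ and those of
$r_2$ outside $E$, all different from $0$ and $\infty$. We may assume that
the cap of $B_1$ is one of the sheets of $r_1$ over the exterior of $E$, and
that the cap of $B_2$ is one of the sheets of $r_2$ over the interior. Then
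$r_1|_{B_1}$ and $r_2|_{B_2}$ glue to a simple branched covering
\[
r:B\to\bp^1
\]
which maps $\gamma$ diffeomorphically onto $E$. We may also assume that
$r(q_1)$ and $r(q_2)$ are distinct regular values of $r$, not in
$E\cup\{0,\infty\}$. We give $B$ the complex structure for which $r$ is
holomorphic.

Let $\cd$ be a union of small disjoint closed disks centered at $0$, at
$\infty$ and at the branch values of $r$, and disjoint from $E$, $r(q_1)$ and
$r(q_2)$. Let $A\subset B$ be the union of those components of $r^{-1}(\cd)$
which contain a ramification point. We fix a trivialization
$p^{-1}(A)=F\times A$ which extends that of $N\times B$.
\end{cnt}

\begin{cnt}\label{formula}
Recall the function $\psi$ of Construction \ref{fiber}, and let
$N':=\{|\psi|>2\}\subset N$. Let $\chi:F\to[0,1]$ be a smooth function,
supported in the interior of $N$ and equal to $1$ on $N'$. Let
$\kappa:B\to[0,1]$ be a smooth function, supported in the interior of $A$ and
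equal to $1$ on an open neighborhood $A'$ of the ramification points. The
function
\[
\tilde\psi:=(\chi+\kappa-\chi\kappa)\,\psi
\]
is defined on $(N\times B)\cup(F\times A)$, and we extend it by zero to
$X_w$. For $\varepsilon>0$ we set
\begin{equation}\label{f}
f_w:=(r\circ p)\cdot(1+\varepsilon\tilde\psi).
\end{equation}
\end{cnt}

Near $p^{-1}(\gamma)$, the function $\tilde\psi$ is supported in $N\times B$,
where the gluing map is the identity. Hence the restrictions of $f_w$ to the
two pieces $p^{-1}(B_i)$ do not depend on $w$, and all the choices below can
be made once for all $w$.

\begin{lema}\label{ispencil}
For small $\varepsilon$, the map $f_w$ satisfies conditions {\rm(1)} and
{\rm(2)} of Definition \ref{pencil}. The two critical points of $p$ are
critical points of $f_w$, and all the other critical points lie over the
interior of $\cd$.
\end{lema}

\begin{proof}
Put $y:=1+\varepsilon\psi$. For small $\varepsilon$, all the zeros and poles
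of $1+\varepsilon\tilde\psi$ lie in $N'\times B$. On this set $f_w=ry$ is
meromorphic, and $y$ is a coordinate with values in $\bp^1$ on each disk of
$N'$. Where $r$ and $y$ are finite and non-zero, the derivative with respect
to $y$ does not vanish. The zeros and poles of $r$ and of $y$ are simple, and
they form a divisor with normal crossings. A crossing of a zero with a pole
is a base point of the required form. A crossing of two zeros, or of two
poles, is a non-degenerate critical point with value $0$ or $\infty$. The
other points of the divisor are regular.

\smallbreak
On the compact set $K:=X_w\setminus(N'\times B)$ the function $\tilde\psi$ is
smooth and finite, so $f_w$ tends to $r\circ p$ in the $C^1$ topology as
$\varepsilon\to0$. The map $r\circ p$ is a submersion, except at the two
critical points of $p$ and along the fibers over the ramification points of
$r$. Near the former, $\tilde\psi=0$, so $f_w=r\circ p$ has the required
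form. On $K\cap(F\times A')$, the map $f_w=ry$ is holomorphic and both
factors are finite and non-zero. Its critical points are the pairs formed by
a critical point of $\psi$ and a ramification point of $r$. They are
non-degenerate, and their values tend to branch values of $r$. For small
$\varepsilon$ there are no further critical points in $K$. This proves (1)
and the last assertion.

\smallbreak
The fibers over $0$ and $\infty$ are unions of smooth fibers of $p$ and of
sections $\{x\}\times B$, $x\in N'$. They are connected, and each of their
components contains a base point. In particular all the fibers are connected.

Suppose that $C$ is a component without base points of the fiber over some
$t\neq0,\infty$. It meets the rest of that fiber in at least one node, so
$[C]^2<0$. For each disk $N''$ of $N'$, the part of the fiber in
$N''\times B$ is the graph of
\[
\psi=\frac{1}{\varepsilon}\Bigl(\frac tr-1\Bigr)
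\qquad\text{over the open set}\qquad
\Bigl\{\Bigl|\frac tr-1\Bigr|>2\varepsilon\Bigr\}\subset B.
\]
By the maximum principle, every component of this open set contains a zero of
$r$, and the point of the graph over such a zero is a base point. Hence
$C\subset K$.

On $K$ the factor $1+\varepsilon\tilde\psi$ is uniformly close to $1$, so
$r(p(C))$ has small diameter in $\bp^1$, uniformly in $t$. Since $C$ is
connected, $p(C)$ lies in a disk which contains at most one of the $q_i$.
Thus $[C]=m[F]+m'[C_i]$ for some integers $m,m'$. Now $C$ is disjoint from
the sections $\{x\}\times B$, where $x$ is a pole of $\psi$. A pole in $D_0$
gives $m=0$, and a pole in $S_a$ gives $m+m'=0$. Therefore $[C]=0$, which is
a contradiction. This proves (2).
\end{proof}

We fix such an $\varepsilon$. To obtain condition (3) we make the usual small
perturbation near the critical points in $N'\times B$ and in $F\times A'$,
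keeping their values in the interior of $\cd$. The vanishing cycles do not
change, so (2) is preserved. The resulting Lefschetz pencil is still denoted
by $f_w$. If $X_w^\circ$ is the closure of $X_w\setminus(N\times B)$, we have
\begin{equation}\label{agree}
f_w=r\circ p\qquad\text{on}\quad X_w^\circ\cap p^{-1}(B\setminus A).
\end{equation}

\begin{lema}\label{partial}
There are a surface $S$, an embedding $F^\circ\subset S$, and tuples $U,V$ of
Dehn twists of $S$, all independent of $w$, such that
$U\cdot{}^{\varphi_w}V$ is a monodromy factorization of $f_w$. Here
$\varphi_w$ is extended to $S$ by the identity.
\end{lema}

\begin{proof}
Let $f$ be the pencil associated with the empty word, for which the gluing is
the identity. Take a reference point on $E$, let $S$ be the corresponding
fiber with disks around the base points removed, and let $U$ and $V$ be the
tuples given by the critical values inside and outside $E$. By \eqref{agree},
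and since $r$ maps $\gamma$ diffeomorphically onto $E$, the product
$F^\circ\times\gamma$ is a subbundle of $f^{-1}(E)\to E$. Along it, the sides
$B_1$ and $B_2$ correspond to the interior and the exterior of $E$.

The pencil $f_w$ is obtained from $f$ by cutting along $p^{-1}(\gamma)$ and
regluing by $\varphi_w\times\mathrm{id}_\gamma$. This map is supported in the
interior of $F^\circ\times\gamma$. So it amounts to the same thing to cut
along $f^{-1}(E)$ and to reglue by this map, extended by the identity. The
vanishing cycles from the interior of $E$ are unchanged, and those from the
exterior are replaced by their images under $\varphi_w$.
\end{proof}

The arc given by Proposition \ref{arc} may be very complicated, and its image
under $r$ need not be embedded. The next result shows that this can be
corrected without changing $r$.

\begin{prop}\label{descend}
If there is an embedded matched arc in $B$ from $q_1$ to $q_2$, then $f_w$
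has a matching path.
\end{prop}

\begin{proof}
Let $\delta:[0,1]\to B$ be such an arc. After an isotopy, $\delta$ avoids the
disks which form $r^{-1}(\cd)$, its interior avoids the preimages of $r(q_1)$
and $r(q_2)$, and $\bar\delta:=r\circ\delta$ is an immersion with only
transverse double points. Since $\delta$ is embedded, the following holds:
\begin{equation}\label{sheets}
\text{each double point of $\bar\delta$ comes from two distinct points of $B$.}
\end{equation}

Assume that there is a double point, and let
$\bar\delta(\theta)=\bar\delta(\theta')$ with $\theta<\theta'$ and $\theta$
minimal. The arc $\bar\delta([0,\theta])$ is embedded, and it meets the rest
of $\bar\delta$ only at its end. Let $\Omega$ be a thin disk neighborhood of
it, disjoint from $\cd$ and from $r(q_2)$. The covering $r$ is trivial over
$\Omega$. The arc $\delta([0,\theta])$ lies in the sheet which contains
$q_1$. By \eqref{sheets}, the point $\delta(\theta')$ lies in a different
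sheet $\Omega'$, which therefore contains no critical value of $p$.

Inside $\Omega$, push the strand of $\bar\delta$ through
$\bar\delta(\theta')$ backwards along $\bar\delta([0,\theta])$ and over the
endpoint $r(q_1)$. This removes one double point and creates none. The move
lifts to a homotopy of $\delta$ inside $\Omega'$, so the new path is still
matched. The remaining double points are untouched, so \eqref{sheets} still
holds. By induction, we may assume that $\bar\delta$ is embedded.

Now $\bar\delta$ joins the critical values $r(q_1)$ and $r(q_2)$ of $f_w$,
and it contains no other because it avoids $\cd$. By \eqref{agree}, the part
of $X_w^\circ$ over $\delta$ is a subfibration of $f_w$ over $\bar\delta$. It
contains both critical points and no base point. The two vanishing cycles are
isotopic in its fiber $F^\circ$, and hence $\bar\delta$ is a matching path.
\end{proof}

\section{Undecidability and finite quotients}

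We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
The pencils $f_w$ and their factorizations are given by Lemmas \ref{ispencil}
and \ref{partial}. The mapping class $\varphi_w$ is obtained by substituting
the fixed mapping classes $P_0^a,\dots,P_k^a\in\Mod(S)$ for the letters of
the word $[w,x_0]$, so it is computable from $w$. Part (a) follows from
Propositions \ref{arc} and \ref{descend}. Part (b) is Proposition
\ref{hurewicz}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{undec}]
Apply Theorem \ref{main} to a group $Q$ as in Fact \ref{wp}. The genus, the
number of base points and the number of critical points of $f_w$ do not
depend on $w$. The tuples $U,V$ and the classes $P_i^a$ form a fixed finite
set of data, so there is an algorithm which produces the factorization of
$f_w$ from $w$.

If $w=1$, then $f_w$ has a matching path, and $X_w$ contains a Lagrangian
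sphere by Fact \ref{symp}. If $w\neq1$, then $X_w$ contains no sphere of
self-intersection $-2$. Hence it contains no Lagrangian sphere, and $f_w$ has
no matching path. An algorithm for (i) or for (ii) would thus solve the word
problem of $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
We keep the same group $Q$. Let $\mathcal W$ be the set of words $w$ such
that the image of $U\cdot{}^{\varphi_w}V$ in some finite quotient of
$\Mod(S)$ has no matching pair. The group $\Mod(S)$ is finitely presented, so
its homomorphisms to finite groups can be listed. For each of them the
Hurwitz orbit of the image is finite and can be computed, as in
\cite{acc:01}. Hence $\mathcal W$ is recursively enumerable.

By Theorem \ref{main}(a), all the words in $\mathcal W$ are non-trivial in
$Q$. The set of trivial words is recursively enumerable and the word problem
is unsolvable, so the set of non-trivial words is not recursively enumerable.
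Thus there is a word $w\neq1$ which does not belong to $\mathcal W$. The
pencil $f_w$ has the required properties.
\end{proof}

\begin{obs}
Theorem \ref{undec} implies that no computable function of the factorization
bounds the number of Hurwitz moves needed to display a matching path, when
one exists. Note also that, for $w\neq1$, no pencil on $X_w$ has a matching
path, so nothing is gained by raising the degree.
\end{obs}

\begin{obs}
The manifolds $X_w$ have infinite fundamental group, and \S 4 depends on
this. Our results do not cover the problem restricted to simply connected
manifolds. The base points are also part of the data. If one blows them up
and allows isotopies in the closed fiber, differences of exceptional classes
may give further matching paths, whose spheres do not lie in $X_w$.
\end{obs}

\end{document}
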